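\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,cite,hyperref}

\newcommand{\NNG}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Maximizing the Sum of Radii of Disjoint Balls\\ with a Nearly Optimal Number of Real Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ centers in a normed space of fixed dimension $d$, we seek nonoverlapping balls around them whose radii have the largest possible sum. Eppstein solved this problem with $O(n^{2-1/d})$ arithmetic operations and comparisons. We solve it exactly, for arbitrary real coordinates, with $n\log^{O(1)}n$ expected operations on real numbers, and we show that $\Omega(n\log n)$ are necessary. The rest of the algorithm works on machine words, and its total expected time is $O(n^{1+\eps})$ for any fixed $\eps>0$. The same bounds hold when the radii have prescribed lower bounds, which answers a question of Eppstein. The algorithm has two parts. A recursion on random spanning trees condenses the real distances into a short stream of sparse integer vectors, and an interior point method that sees only this stream discards the constraints that are not tight.
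\end{abstract}

\section{Introduction}

We study how large a family of balls with fixed centers can be made before two of them overlap.

\begin{definition}
Let $p_1,\dots,p_n$, $n\ge2$, be distinct points of a metric space, with distances $d_{ij}$. Radii $r_i\ge0$ are \emph{nonoverlapping} if $r_i+r_j\le d_{ij}$ whenever $i\ne j$. They are \emph{optimal} if, subject to this condition, they maximize $\sum r_i$.
\end{definition}

Eppstein~\cite{Epp} found optimal radii in time $O(n^3)$ for general metrics. His main theorem lowers this to $O(n^{2-1/d})$ for Euclidean space of fixed dimension $d\ge 2$, and gives the same bound in expectation for any convex distance function. These bounds are strongly polynomial: they do not depend on the precision of the input. This matters here because Euclidean distances are irrational, and no polynomial bound is known on the number of bits needed to compare two sums of them.

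We use the same real RAM model, and we also count separately the steps that touch real numbers.

\begin{definition}
A \emph{real operation} is a distance computation, an arithmetic operation, or a comparison, applied to real numbers. There is no floor function. The \emph{time} of an algorithm counts its real operations together with its operations on words of $O(\log n)$ bits.
\end{definition}

Real operations are the costly steps of exact geometric computation, and they are the steps counted by lower bounds for algebraic computation trees. We determine their number up to a polylogarithmic factor.

\subsection{New results}
Fix any $\eps>0$. Hidden constants, including exponents of logarithms, may depend on $\eps$. Our algorithms are randomized and always correct, and their bounds hold in expectation on every input.
\begin{itemize}
\item In any fixed dimension, under any fixed convex distance function, optimal radii can be found with $n\log^{O(1)}n$ real operations and in time $O(n^{1+\eps})$ (Theorem~\ref{thm:main}).
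\item Already in the Euclidean plane, $\Omega(n\log n)$ real operations are necessary (Theorem~\ref{thm:lower}).
\item The upper bounds persist when each radius is confined to its own interval and has a polynomially bounded integer weight (Theorem~\ref{thm:bounds}). Eppstein asked whether lower bounds on the radii can be combined with a geometric speedup.
\item For general metrics, the bounds are $n^2\log^{O(1)}n$ real operations and time $O(n^{2+\eps})$.
\end{itemize}
We do not obtain total time $n\log^{O(1)}n$, and the algorithm is not meant to be practical.

\subsection{Related research}

J\"unger and Pulleyblank~\cite{JP} introduced this linear program as a relaxation of Euclidean matching. Eppstein solved it through weighted bipartite matching, refining the separator method of Lipton and Tarjan~\cite{LT}. We know of no published improvement to his strongly polynomial bound.

Minimum-cost flow with polynomially bounded integer data can now be solved in almost-linear time~\cite{CKL,BCK}, and even in near-linear time~\cite{Wice}. These algorithms approximate optimal radii very well, but their running times grow with the precision. For real data, Orlin's algorithm~\cite{Orlin} has a roughly quadratic bound on our instances. Hair, Li, Li and Zhang~\cite{HLLZ} obtain almost-linear time for the special case of shortest paths with real weights.

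We borrow several ideas. Fixing variables after solving a rounded problem goes back to Tardos~\cite{Tardos}, and skipping straight parts of a central path goes back to Vavasis and Ye~\cite{VY}. Our centering steps are those of van den Brand et al.~\cite{BCK}, with a truncated barrier like that of Li and Wice~\cite{LW}. Recursing on a tree together with recently inserted edges follows~\cite{Madry,CKL,BCK}. Our random trees come from the constructions of R\"acke~\cite{Racke} and M\k{a}dry~\cite{Madry}.

\section{Applications}

\subsection{Map labeling}
If the disks serve as labels on a map, none of them should be too small, yet an unconstrained optimum can contain disks of radius zero. Eppstein enforced a minimum radius by passing to a new metric, which loses the geometry and costs cubic time. Theorem~\ref{thm:bounds} takes time $O(n^{1+\eps})$ and lets each label have its own limits and priority.

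\subsection{Metric embedding into stars}
A non-contracting embedding of a metric into a star assigns hub distances $h_i\ge0$ with $h_i+h_j\ge d_{ij}$. Let $D$ be the diameter. As observed in~\cite{Epp}, the substitution $r_i=D-h_i$ turns the minimization of $\sum h_i$ into radius-sum maximization for the metric $2D-d_{ij}$, with radii in $[0,D]$. We therefore solve it in time $O(n^{2+\eps})$ instead of $O(n^3)$.

\section{Equivalence to difference constraints}

Our graphs are directed and may have parallel edges. Trees, cuts and cycles ignore the directions, except that an edge traversed backward contributes with a minus sign to a sum along a path or cycle.

\begin{definition}
A \emph{potential} is a function $y$ on the vertices. Its \emph{gradient} is $\nabla y_e=y_v-y_{v'}$ for an edge $e$ from $v'$ to $v$. Two edge vectors are \emph{equivalent}, written $r\equiv r'$, if they differ by a gradient. They then have equal sums around every cycle.

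A \emph{potential problem} consists of a strongly connected graph with $m$ edges, real costs $c_e$, and an integer vertex vector $b$ with sum zero and $\|b\|_1=m^{O(1)}$. The task is to maximize $\ip by$ subject to $\nabla y\le c$. We assume that these constraints are feasible.
\end{definition}

\begin{definition}
Let $\delta_i=\min_{j\ne i}d_{ij}$. The \emph{nearest-neighbor overlap graph} $\NNG$ has an edge $ij$ whenever $d_{ij}\le\delta_i+\delta_j$.
\end{definition}

The next lemma is Eppstein's double cover argument, with the bounds on the radii made explicit.

\begin{lemma}\label{lem:reduce}
Given $\NNG$, finding optimal radii reduces in linear time to a potential problem with $O(n+|E(\NNG)|)$ edges.
\end{lemma}
\begin{proof}
Use vertices $o$, $i^+$ and $i^-$, and maximize $\sum_i(y_{i^+}-y_{i^-})$ subject to
\begin{equation}\label{eq:box}
0\le y_{i^+}-y_o\le\delta_i,\qquad 0\le y_o-y_{i^-}\le\delta_i
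\end{equation}
for each $i$, and to $y_{i^+}-y_{j^-}\le d_{ij}$ and $y_{j^+}-y_{i^-}\le d_{ij}$ for each edge $ij$ of $\NNG$. The edges for~\eqref{eq:box} make the graph strongly connected.

Nonoverlapping radii satisfy $r_i\le\delta_i$, so they give a feasible potential $y_o=0$, $y_{i^\pm}=\pm r_i$ of value $2\sum r_i$. Conversely, a feasible potential gives radii $r_i=(y_{i^+}-y_{i^-})/2\in[0,\delta_i]$ whose sum is half its value. They satisfy $r_i+r_j\le d_{ij}$ on edges of $\NNG$ by averaging, and on other pairs because $r_i+r_j\le\delta_i+\delta_j$.
\end{proof}

Now fix a potential problem with vertex set $V$, and assume that $m$ exceeds a suitable constant. We remove degeneracy in the standard way. Choose a vertex $o$, replace $b_v$ by $|V|b_v+1$ for each $v\ne o$, and reset $b_o$ to make the sum zero. From now on $b$ is this new vector, and $M=\|b\|_1$.

\begin{lemma}\label{lem:basis}
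There are a spanning tree $T^*$, an edge vector $x$, and an optimal solution $y^*$ of the original problem with the following properties. The \emph{slack} $s=c-\nabla y^*\ge0$ vanishes on $T^*$. The vector $x$ vanishes off $T^*$, satisfies $1\le x_e\le M/2$ on $T^*$, and has $\ip x{\nabla z}=\ip bz$ for all $z$.
\end{lemma}
\begin{proof}
The dual program asks for a cheapest nonnegative flow $x$ with net inflows $b$. It is feasible by strong connectivity, so it has an optimal basis $T^*$, with a flow $x$ and a feasible potential $y^*$. The flow on a tree edge is $\pm(|V|a+|S|)$, where $S$ is the side not containing $o$ and the integer $a$ is the original demand of $S$. Since $0<|S|<|V|$, this flow is a nonzero integer, and its positivity implies $\pm a\ge0$. Thus $T^*$ also carries a nonnegative flow for the original demands, and $y^*$ is optimal for them by complementary slackness.
\end{proof}

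The algorithm does not know $T^*$, $x$ or $s$. It removes edges of positive slack until $c\equiv0$ on the remaining set $A$. At that point $s$ is a gradient on $A$ that vanishes on $T^*\subseteq A$. Hence $s=0$ on $A$, and summing costs along any spanning tree of $A$ recovers $y^*$ up to a constant.

\section{Small equivalent vectors from cut sparsifiers}

This section and the next use no real operations. Call a number \emph{short} if it is bounded by $m^{O(1)}$ and lies on a fixed grid of spacing $m^{-O(1)}$. Given positive edge capacities $u$, write $\|r\|=\sum_eu_e|r_e|$. For a graph $H$ with edge labels $r$, let
\[ N(H)=\min_y\|r-\nabla y\|. \]
Our goal is to maintain an approximate minimizer while $H$ changes.

\subsection{Known data structures}

We use three results of van den Brand et al.~\cite{BCK}. All are deterministic and apply to short data. Below, $\gamma=m^{o(1)}$ is a common bound for their losses on graphs of size at most $m^{1+o(1)}$. Amortized bounds allow $m^{1+o(1)}$ time for initialization, and extend to long sequences by periodic rebuilding.

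\begin{lemma}[Tree cut sparsifier~\cite{BCK}]\label{lem:tree}
For a capacitated graph $F$ undergoing edge insertions and deletions, one can explicitly maintain, in amortized time $\gamma$, a capacitated tree $T$ whose vertices include those of $F$ and whose paths have at most $\gamma$ edges. For any two disjoint vertex sets of $F$, the minimum cut between them in $T$ is at least that in $F$ and at most $\gamma$ times that in $F$.
\end{lemma}

In particular, the capacity of a tree edge is at least that of the cut it defines in $F$. This remains true when we round the capacities down to the grid. Also, every potential $z$ on $F$ extends to $T$ with
\begin{equation}\label{eq:extend}
\|\nabla z\|_T\le\gamma\|\nabla z\|_F.
\end{equation}
To see this, write $z$ as a constant plus a positive combination of the indicators of its level sets, and extend each indicator by a minimum cut of $T$.

\begin{lemma}[Min-ratio cut~\cite{BCK}, in the form stated in~\cite{LW}]\label{lem:ratio}
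Consider a capacitated graph, a vertex vector $g$ with sum zero, and a threshold $0<\Delta<1$. There is a structure that supports edge insertions and deletions, transfers of $g$ between two vertices, and queries to a potential $Z$. It holds an implicit vertex set $C$ and reports $g(C)\le0$ and a positive number $U\ge u(\partial C)$ with
\[ g(C)/U\le\gamma^{-1}\min_S g(S)/u(\partial S). \]
A \emph{toggle} adds a given amount in $(0,1/U]$ to $Z$ on $C$. It returns a set containing every edge for which $u_e\nabla Z_e$ has changed by at least $\Delta$ since the edge was inserted or last returned. The amortized time per operation, and the amortized number of returned edges per toggle, are at most $\gamma/\Delta$.
\end{lemma}

\begin{lemma}[Decremental flow~\cite{BCK}]\label{lem:decr}
For a network of at most $\ell=m^{\Omega(1)}$ edges undergoing deletions, one can decide after each deletion whether a circulation of cost at most a given threshold exists, in total time $\gamma\ell$.
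\end{lemma}

By duality, $N(H)$ is the maximum of $\ip rf$ over circulations with $|f_e|\le u_e$. So Lemma~\ref{lem:decr} detects when $N$ falls below a threshold. A minimizing $y$ consists of the optimal vertex prices for this circulation problem, and can be found in expected near-linear time~\cite[Theorem~2.1]{Wice}. It is short after a shift in each component.

\subsection{The steering structure}

\begin{lemma}\label{lem:steer}
There is $\Gamma=m^{o(1)}$ such that, for every $\eta\in(0,1)$ with $1/\eta=m^{o(1)}$, the following structure exists. It stores a graph $H$ with $O(m)$ vertices, at most $m$ edges, and short labels and capacities. It holds an implicit vector $w\equiv r$ and reports a number $\nu$ with
\[ \|w\|\le\nu\le\Gamma N(H). \]
Each edge has a counter $z_e$, initially zero. One may insert an edge, delete an edge, or \emph{read} an edge, which returns its counter and resets it to zero. A \emph{step}, of short length $\delta\ge0$ with $\delta\nu\le1$, adds $\delta w$ to the counters. It then reads and reports every edge with $u_e|z_e|\ge\eta$, and no edge with $u_e|z_e|<\eta/2$. Any $Q=m^{O(1)}$ operations take expected time $O((m+Q)m^\eps)$.
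\end{lemma}

A step increases $\|z\|$ by at most one, so there are at most $2/\eta$ reports per step, amortized.

\begin{proof}
Fix an integer $D>1/\eps$ and put $k=m^{1/D}$. The structure is recursive. Level $i$ holds at most $n_i$ edges, where $n_0=m$ and $n_{i+1}=(2\gamma+1)\lceil n_i/k\rceil$. Level $D$ has $m^{o(1)}$ edges. It recomputes an optimal $w$ after every update and keeps its counters explicitly. We describe a level $i<D$, using primes for objects of level $i+1$.

\smallskip\noindent\emph{The smaller graph.}
Divide the updates into \emph{epochs} of length $\lceil n_i/k\rceil$. Let $K$ consist of the present edges inserted in this epoch, and let $F=H\setminus K$. Within an epoch $F$ only loses edges. Maintain the tree $T$ of Lemma~\ref{lem:tree} for $F$, across all epochs, rooted at a fixed vertex of $H$.

Divide each epoch into \emph{stages}. A stage begins by computing a minimizer $y$ for $F$, with $y=0$ at isolated vertices. It ends when Lemma~\ref{lem:decr} finds that $N(F)$ is below half its value at the start of the stage. Because the data are short, an epoch has $O(\log m)$ stages. At all times
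\begin{equation}\label{eq:stage}
\|r-\nabla y\|_F\le2N(F)\le2N(H).
\end{equation}
Let $T_K$ be the union of the tree paths from the root to the endpoints of $K$. The graph $H'$ consists of $K$, with labels $r-\nabla y$, and the edges of $T_K$ of positive capacity, with label zero. It has at most $n_{i+1}$ edges. Its threshold is $\eta'=\eta/(8\gamma)$.

\smallskip\noindent\emph{The vector $w$.}
Write $w'=r'+\nabla\zeta$ for a potential $\zeta$ on the vertices of $T_K$, and extend $\zeta$ to be constant across the other edges of $T$. Define
\[ w=r-\nabla y+\nabla\zeta,\qquad \nu=\|r-\nabla y\|_F+\nu'. \]
Then $w=w'$ on $K$. For $e\in F$, the term $\nabla\zeta_e$ is the sum of $w'$ over the edges of $H'$ on the tree path of $e$, since that path has no edge of capacity zero. Tree capacities dominate their cuts, so $\|\nabla\zeta\|_F\le\|w'\|_{T_K}$, and hence $\|w\|\le\nu$.

Let $\hat y$ be a minimizer for $H$. By~\eqref{eq:stage}, $\|\nabla(\hat y-y)\|_F\le3N(H)$. Extending $\hat y-y$ by~\eqref{eq:extend} and using it as a potential on $H'$ shows that $N(H')\le(1+3\gamma)N(H)$. We may therefore take $\Gamma=2+(1+3\gamma)\Gamma'$, which is $m^{o(1)}$ after $D$ levels and does not depend on $\eta$.

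\smallskip\noindent\emph{Shifting one side of a tree edge.}
Keep a structure of Lemma~\ref{lem:ratio} on $F\cup T$, with $\Delta=\eta/8$ and $g=0$. In it, give every tree edge a huge short capacity, more than $2\gamma$ times any true capacity in $T$. To raise $Z$ on one side of a tree edge $f$, temporarily give $f$ its true capacity $u_f$, and set $g=-1$ at its endpoint on that side and $g=1$ at its other endpoint. That side has ratio at most $-1/(2u_f)$. So the set $C$ has $g(C)=-1$ and $u(\partial C)\le U\le2\gamma u_f$. It therefore cuts no other tree edge, and it is the desired side. Thus $O(\gamma)$ toggles change $\nabla Z_f$ by any amount of magnitude at most $2/u_f$, leaving $\nabla Z$ unchanged on the other tree edges.

\smallskip\noindent\emph{The counters.}
For $e\in F$ we represent $z_e$ as a sum of three parts:
\begin{enumerate}
\item an explicit part $a_e$, which grows at rate $r_e-\nabla y_e$ with the total step length;
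\item the change in $\nabla Z_e$ since $e$ was last inserted or returned;
\item the sum of the counters of $H'$ along the tree path of $e$.
\end{enumerate}
For $e\in K$, the first part has rate zero, the second is absent, and the third is the counter of $e$ in $H'$.

Whenever a tree edge $f$ is read in $H'$, we add the value to $\nabla Z_f$ by shifting. This value has magnitude at most $(\eta'+1)/u_f$. Whenever an edge of $K$ is read in $H'$, or an edge of $F$ is returned by a toggle, we move the corresponding part into $a_e$. None of these transfers changes any $z_e$. To read $e$, we read the at most $\gamma$ counters in its third part, collect the second part and reset it by reinsertion, and return and clear $a_e$.

A step is first performed in $H'$, and the resulting transfers are made. The second and third parts then each have magnitude at most $\eta/(8u_e)$, because tree edges on the path of $e$ have capacity at least $u_e$. It therefore suffices to report the edges with $u_e|a_e|\ge3\eta/4$, which we find with a priority queue.

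\smallskip\noindent\emph{Changes to the tree.}
After an update, let $J$ be the set of endpoints of the edges of $T$ or $K$ that have changed. Using the old tree, read and remove from $H'$ all edges on paths from the root to $J$. Every other tree edge has no vertex of $J$ below it, so it keeps both its cut and its membership in $T_K$. Hence switching to the new tree changes no third part. Then insert into $H'$ the appropriate edges on the new paths from the root to $J$. With dynamic trees~\cite{AHLT} this costs $|J|m^{o(1)}$ time and operations on $H'$. At the end of a stage or epoch we read and remove all of $H'$, move $K$ into $F$ if the epoch is over, and rebuild $H'$, the rates and the queue. The values $a_e$ are kept.

\smallskip\noindent\emph{Time.}
Each operation causes $m^{o(1)}$ operations at the next level, amortized. A stage costs $n_im^{o(1)}$, which is $km^{o(1)}$ per update, and all other work is $m^{o(1)}$ per operation. Summing over the $D+1$ levels gives $(m+Q)km^{o(1)}$.
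\end{proof}

\section{From hints to removed edges}

We next give a procedure that removes edges roughly in decreasing order of slack, without access to the costs. Let $A$ be the set of remaining edges, initially all of them.

\begin{definition}
A \emph{hint of strength} $\tau\ge0$ is an integer vector $h$ on $A$ such that $h\equiv\tau c+\rho$ on $A$ for some $\rho$ with $\|\rho\|_\infty\le m$. Its \emph{size} is one plus its number of nonzero entries.
\end{definition}

\begin{lemma}\label{lem:prune}
Let $R=8Mm^7$. There is an algorithm that is given the graph and $b$, and processes online up to $m^2$ hints with entries of magnitude $m^{O(1)}$. After each hint, if $t$ is the total strength so far, then every removed edge has $ts_e\ge1$ and every remaining edge has $ts_e\le R$. For hints of total size $S$, the expected time is $O((m+S)m^\eps)$.
\end{lemma}

\begin{proof}
Put $\Lambda=m^3$, $\xi=1/(4Mm^4)$, $\kappa=1/(8\Gamma)$ and $\eta=\kappa/(10\gamma)$. We maintain an edge vector $\sigma$, initially zero. Define
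\[ \phi(a)=\max(a,1/M),\qquad
\Psi=\sum_{e\in A}\Bigl(x_e\sigma_e+\int_{\sigma_e}^{2\Lambda}\frac{da}{\phi(a)}\Bigr). \]
The initial value of $\Psi$ is $\Psi_0=m(1+\ln(2\Lambda M))=O(m\log m)$. While $\sigma\le2\Lambda$, every term is nonnegative. Moreover, the term of an edge of $T^*$ is at least $|\sigma_e|$, because $1\le x_e\le M-1$.

\smallskip\noindent\emph{The algorithm.}
Store $A$ in a min-ratio cut structure with $\Delta=\eta$ and in a steering structure with threshold $\eta$. Both use the same capacities $u$. The labels are $\xi h$ for the current hint $h$, and $g$ is defined by $\ip gz=\ip bz-\ip u{\nabla z}$. Toggles change $\sigma$ by the change in $\nabla Z$, and steps change it by $\delta w$.

We \emph{refresh} an edge initially, when its label changes, and when either structure reports it. To do so, compute $\sigma_e$ from its previous value, its counter and $Z$. If $\sigma_e\ge\Lambda$, remove $e$. Otherwise reinsert it in both structures with a short capacity satisfying $|u_e\phi(\sigma_e)-1|\le\eta$. In either case update $g$.

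For each hint, repeat the following until the step lengths sum to one.
\begin{itemize}
\item If $g(C)/U\le-\kappa/\gamma$, toggle by a short amount in $[\eta/(2U),\eta/U]$.
\item Otherwise take a step. Use all the remaining length $\delta$ if $\delta\nu\le\eta$, and otherwise a short length with $\eta/2\le\delta\nu\le\eta$.
\end{itemize}

\smallskip\noindent\emph{Stability.}
Every move changes $\sigma$ by a vector $v$ with $\|v\|\le\eta$. So, even during a move, $\sigma_e$ is within $3\eta/u_e$ of its value at the last refresh. Since $\phi$ is 1-Lipschitz, $|u_e\phi(\sigma_e)-1|\le4\eta$. It follows that $\sigma_e\le\frac32\Lambda$ and $|1/\phi(\sigma_e)-u_e|\le5\eta u_e$. The move therefore decreases $\Psi$ by at least
\[ G(v)-5\eta\|v\|,\qquad\text{where } G(v)=\ip{u-x}v. \]
Removing an edge does not increase $\Psi$.

\smallskip\noindent\emph{Progress.}
Assume inductively that $T^*\subseteq A$, so that $G(\nabla z)=-\ip gz$. A toggle by $a$ decreases $\Psi$ by at least $aU(\kappa/\gamma-5\eta)\ge2\eta^2$.

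When we take a step, every cut has $|g(S')|\le\kappa u(\partial S')$. Summing over level sets gives $|G(\nabla z)|\le\kappa\|\nabla z\|$ for all $z$. Since $c\equiv s$, we can write $w=\xi\tau s+\xi\rho+\nabla z$. Put $Y=\|\xi\tau s\|$ and $\omega=2Mm^2\xi=1/(2m^2)$. Both $\|\xi\rho\|$ and $|G(\xi\rho)|$ are at most $\omega$. The key point is that
\[ G(\xi\tau s)=Y, \]
because $s\ge0$ and $\ip xs=0$. Also $\nu\le\Gamma(Y+\omega)$, because $\xi\tau s+\xi\rho$ is equivalent to the labels. Hence $Y\ge8\kappa\nu-\omega$, and
\[ G(w)\ge Y-\omega-\kappa(\nu+Y+\omega)\ge6\kappa\nu-2\omega. \]
So a step decreases $\Psi$ by at least $5\kappa\delta\nu-2\omega\delta$. The first term is at least $2\eta^2$, except possibly in the last step of a hint. The terms $2\omega\delta$ sum to at most one over all hints.

Thus $\Psi\le\Psi_0+1$ throughout. Edges of $T^*$ have $|\sigma_e|\le\Psi_0+1<\Lambda$ and are never removed, which completes the induction. Apart from one step per hint, there are $O(\Psi_0/\eta^2)=m^{1+o(1)}$ moves. These moves and the label changes cause $(m+S)m^{o(1)}$ refreshes. The time bound follows from Lemma~\ref{lem:steer}, applied with $\eps/2$.

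\smallskip\noindent\emph{Which edges are removed.}
Let $t$ include the processed fraction of the current hint. Then $\sigma\equiv\xi ts+\hat\rho$ with $\|\hat\rho\|_\infty\le\xi m^3$. For $e\notin T^*$, summing around its fundamental cycle in $T^*$ gives
\[ |\sigma_e-\xi ts_e|\le m(\Psi_0+1)+1\le\Lambda/2. \]
So $\xi ts_e\ge\Lambda/2$ when $e$ is removed, and $\xi ts_e\le2\Lambda=\xi R$ while it remains.
\end{proof}

\section{From real costs to hints}

It remains to produce hints of small total size with few real operations. For a spanning tree $T$ and a vector $r$, let $r^T$ be the unique vector equivalent to $r$ that vanishes on $T$. Its other entries are the sums of $r$ around the fundamental cycles. If few fundamental cycles meet the edges of largest slack, then $c^T=s^T$ has few large entries, and rounding it gives a sparse hint. We do not know which edges have the largest slack, so we choose the tree at random.

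\subsection{Spanning trees with small fundamental cuts}

\begin{definition}
For $e\in T$, let $X_T(e)$ be the fundamental cut of $e$, including $e$ itself. For $e\notin T$, let $X_T(e)=\{e\}$. A non-tree edge lies in $X_T(e)$ exactly when its fundamental cycle contains $e$.
\end{definition}

\begin{lemma}\label{lem:compose}
Let $T$ be a spanning tree of a capacitated graph $A_0$, let $A$ be a connected spanning subgraph, and let $\Phi\subseteq T\cap A$. Extend $\Phi$ to a spanning tree $T'$ of $A$ by a random spanning tree of $A/\Phi$ in which $\E\,u(X(e))\le\alpha u_e$ for each edge, where $\alpha\ge1$. Then $\E\,u(X_{T'}(e))$ is at most $\alpha u_e$ for $e\in A\setminus\Phi$, and at most $\alpha u(X_T(e))$ for $e\in\Phi$.
\end{lemma}
\begin{proof}
For $e\notin\Phi$, contracting $\Phi$ does not change $X_{T'}(e)$. For $e\in\Phi$, any cycle through $e$ crosses the cut $X_T(e)$ at a second edge, which is not in $\Phi$. So $X_{T'}(e)$ is covered by $\{e\}$ and the sets $X_{T'}(f)$ for the other edges $f\in X_T(e)\cap A$. Now take expectations.
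\end{proof}

The following is M\k{a}dry's construction~\cite{Madry}, adapted to give spanning trees.

\begin{lemma}\label{lem:sample}
There is $\alpha=\log^{O(1)}m$ such that, in a connected graph with $\ell\le m$ edges, a spanning tree with $\E|X_T(e)|\le\alpha$ for every edge can be sampled in expected time $O(\ell m^\eps)$, without real operations.
\end{lemma}
\begin{proof}
We prove $\E\,u(X_T(e))\le\alpha u_e$ for capacities $1\le u_e\le m^{O(1)}$. Put $k=\lceil m^{\eps/2}\rceil$, and write $\chi_f=u(X_T(f))/u_f$.

Given positive weights $p$, let $\hat p_e=p_e/\|p\|_1+1/\ell$. Replace each edge by $\lceil\ell\hat p_e\rceil$ copies of length $\hat p_e/u_e$, and compute in near-linear time a spanning tree of polylogarithmic average stretch~\cite{EEST}. It satisfies
\[ \sum_{f\in T}\hat p_f\chi_f=\sum_e\hat p_e\operatorname{stretch}(e)\le\beta \]
for an integer $\beta=\log^{O(1)}m$. Put $W=\beta k$. Fewer than $\ell/k$ tree edges have $\chi_f>W$. Let $\Phi$ be the forest formed by the other tree edges.

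Start from $p=1$ and do this $W$ times, each time multiplying $p_f$ by $1+\chi_f/W\ge2^{\chi_f/W}$ for $f\in\Phi$. Each round multiplies $\|p\|_1$ by at most $1+\beta/W$, so at the end $\|p\|_1\le\ell\exp(\beta)$. Hence, in a uniformly random round, each edge $f$ has $\E[\chi_f1_{f\in\Phi}]\le\log_2\ell+2\beta$. (Rounding the weights up to $O(\log m)$ significant bits adds only a constant.) Choose such a round and contract $\Phi$, leaving fewer than $\ell/k+1$ vertices.

If more than one vertex is left, apply the cut sparsifier of Bencz\'ur and Karger~\cite{BK}. In near-linear time it samples edges and scales up their capacities, so that $\E u'_e=u_e$. With probability $1-m^{-C}$, for any chosen constant $C$, it has $O((\ell/k)\log m)$ edges and preserves all cuts within a factor of two. Recurse on it. If it is disconnected, has too many edges, or has more than twice the total capacity, use an arbitrary spanning tree instead.

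If the recursion achieves $\alpha'$, then in the contracted graph
\[ \E\,u(X(e))\le u_e+2\alpha'\,\E u'_e+m^{-C}\|u\|_1\le(2\alpha'+2)u_e. \]
Lemma~\ref{lem:compose} now gives $\alpha=O(\alpha'(\beta+\log m))$. The recursion has depth $O(1/\eps)$.
\end{proof}

\subsection{The recursion}

Computing $c^T$ afresh for each hint would be too expensive. Instead we repeatedly pass to vectors with fewer nonzero entries, each of which represents $c$ accurately down to some scale.

Let $\mu=1/t$, initially $\infty$, be the current \emph{scale}. By Lemma~\ref{lem:prune}, removed edges have $s_e\ge\mu$, and remaining edges have $s_e\le R\mu$. In particular $A$ stays connected. A call $\textsc{Descend}(q,r,\mu_0)$ tries to lower the scale to $\mu_0\ge0$. At recursion depth $j$, its vector $r$ has at most $q$ nonzero entries and satisfies
\begin{equation}\label{eq:inv}
c\equiv r+\rho\ \text{ on }A,\qquad\text{for some $\rho$ with }\|\rho\|_\infty\le j\mu_0.
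\end{equation}
We call $q$ the \emph{size} of the call. The first call is $\textsc{Descend}(Q_0,c,0)$, where $Q_0$ is the least power of four that is at least $m$.

If $q<1$ then $r=0$. If also $\mu_0=0$, then $c\equiv0$ on $A$, and the whole algorithm halts. If instead $0<\mu_0<\mu$, we issue the zero vector as a hint of strength $1/\mu_0-1/\mu$, which is valid by~\eqref{eq:inv}. The call then returns.

If $q\ge1$, we repeat the following \emph{iteration} while $\mu>\mu_0$.
\begin{enumerate}
\item Draw a random spanning tree $T'$ of $A$ and compute $r^{T'}$. Form $r'$ by keeping its $\lfloor q/4\rfloor$ entries of largest magnitude, and let $\theta=\|r^{T'}-r'\|_\infty$. Call $\textsc{Descend}(q/4,r',\max(\mu_0,\theta))$.
\item If still $\mu>\mu_0$, draw a new random spanning tree $T''$ of $A$. Let $\mu'=\max(\mu_0,\mu/(4m^2R))$ and $\tau=1/\mu'-1/\mu$. Round $\tau r^{T''}$ toward zero and issue it as a hint of strength $\tau$, so that $\mu$ becomes $\mu'$.
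\end{enumerate}
The call in step~1 satisfies~\eqref{eq:inv}. The vector in step~2 is a hint because its error is at most $j+1\le m$. Since $r\equiv s-\rho$, the entries of $r^{T''}$ have magnitude at most $m(R+j)\mu$. So the entries of the hint are polynomially bounded, and each is found by binary search with $O(\log m)$ real operations.

To draw trees quickly, we reuse most of an earlier tree. Let $k=\Theta(m^\eps)$ be a power of four, and put $Q_i=Q_0/k^i$. The calls with $Q_{i+1}<q\le Q_i$ and $q\ge1$ form \emph{stratum} $i$. There are $O(1/\eps)$ strata. Calls of size $Q_i$ are the \emph{heads} of their stratum.

For $i\ge1$, the \emph{base tree} $T$ of a head is the tree that its parent has just drawn in step~1. Within the head, an edge has \emph{weight} $\lambda(e)=|X_T(e)|$, measured in the graph at the start of the head. For $i=0$, take $T=\emptyset$ and $\lambda=1$. The head and its descendants in stratum $i$ draw each tree by extending $\Phi=T\cap A$, applying Lemma~\ref{lem:sample} to the non-loop edges of $A/\Phi$. By Lemma~\ref{lem:compose}, whatever has happened earlier,
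\begin{equation}\label{eq:load}
\E|X_{T'}(e)|\le\alpha\lambda(e)\qquad\text{for all }e\in A.
\end{equation}
All these trees contain $\Phi$, so the vectors $r$ of these calls vanish on $\Phi$.

Finally, after each hint, a head is \emph{aborted} if the edges removed since it began have total weight more than $Q_i$. It then returns at once, interrupting all calls inside it. The first call is never aborted. The scale is finite after an abort, as it is after a normal return, so step~2 is well defined. An iteration that is interrupted, or during which the algorithm halts, counts as the last iteration of its call.

\subsection{Counting the iterations}

\begin{lemma}\label{lem:progress}
At the start of an iteration, let $\theta^*\ge0$ and $B=\{e\in A:s_e>\theta^*\}$. Suppose that $\sum_{e\in B}|X_{T'}(e)|\le q/4$ and that the iteration is not the last of its call. Then $\theta^*>0$, and the iteration removes every edge with $s_e\ge\theta^*$.
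\end{lemma}
\begin{proof}
We first show that $\mu\le m\theta^*+m^2\mu_0$ after step~1. At most $\lfloor q/4\rfloor$ fundamental cycles meet $B$. Around any other, $r\equiv s-\rho$ has a sum of magnitude at most $m(\theta^*+j\mu_0)$. This bounds $\theta$, and proves the claim if the recursive call returns normally. If instead that call is an aborted head, its base tree is $T'$ and it has removed weight more than $q/4$. It has therefore removed an edge $e\notin B$, and $\mu\le s_e\le\theta^*$.

Since the iteration is not the last, step~2 divides the scale by $4m^2R$ and leaves it above $\mu_0$. The new scale satisfies $4m^2R\mu\le m\theta^*+m^2\mu$, so $0<R\mu<\theta^*$. Every remaining edge has $s_e\le R\mu$.
\end{proof}

Taking $\theta^*=\max_{e\in A}s_e$ shows that every iteration, other than the last of its call, removes an edge. So each depth has at most $m$ more iterations than the preceding depth. There are thus $O(m\log^2m)$ hints, and the limit of $m^2$ in Lemma~\ref{lem:prune} is never reached. The first call cannot return, because its target is zero. Hence the algorithm always halts with $c\equiv0$ on $A$.

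\begin{lemma}\label{lem:count}
The expected number $I(q)$ of iterations in calls of size $q$ is at most $(m/q)\log^{O(1)}m$.
\end{lemma}
\begin{proof}
Let $q$ belong to stratum $i$. At the start of an iteration, choose the least $\theta^*\ge0$ for which $B$ has weight at most $q/(8\alpha)$. Call the iteration \emph{good} if $\sum_{e\in B}|X_{T'}(e)|\le q/4$. By~\eqref{eq:load} and Markov's inequality, this has conditional probability at least $1/2$.

By Lemma~\ref{lem:progress} and the minimality of $\theta^*$, a good iteration that is not last removes weight more than $q/(8\alpha)$. Such iterations finish before their head is aborted, so each head contains at most $8\alpha Q_i/q$ of them. Set $I(4Q_0)=1$. The expected number of calls of size $q$ is then $I(4q)$, and the expected number of heads of stratum $i$ is $I(4Q_i)$. Therefore
\[ \tfrac12I(q)\le I(4q)+\frac{8\alpha Q_i}{q}\,I(4Q_i). \]
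For $J(q)=qI(q)$, this reads $J(q)\le\frac12J(4q)+4\alpha J(4Q_i)$. By induction, $J(q)\le8\alpha J(4Q_i)$ throughout stratum $i$. Hence $J(q)\le4Q_0(8\alpha)^{i+1}$, and $i=O(1/\eps)$.
\end{proof}

\begin{theorem}\label{thm:lp}
A potential problem can be solved with $m\log^{O(1)}m$ expected real operations and in expected time $O(m^{1+\eps})$.
\end{theorem}
\begin{proof}
Run the recursion, and recover $y^*$ as described after Lemma~\ref{lem:basis}.

To compute $r^{T'}$, contract the edges of $T'$ on which $r$ is zero. At most $q$ tree edges are left, so the required potential takes $O(q)$ real operations. Only edges in $X_{T'}(e)$ for some $e$ with $r_e\ne0$ need a new value, and they are identified without real operations. Each such $e$ lies outside $\Phi$ and has weight one. By~\eqref{eq:load}, the expected number of new values is at most $\alpha q$. The same holds for $T''$. Including selection and rounding, an iteration takes $O(\alpha q\log m)$ expected real operations and issues a hint of expected size $O(\alpha q)$. By Lemma~\ref{lem:count}, both totals are $m\log^{O(1)}m$.

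For the time bound, each stratum $i\ge1$ stores $\Phi$ in a dynamic forest. It also stores the graph as of the start of its current head in a dynamic minimum spanning forest structure~\cite{HLT}, with length zero on $T$ and one elsewhere. Both have polylogarithmic amortized update time. To list $X_T(e)$ for a tree edge $e$, delete $e$, keep deleting the replacement edge until there is none, and then restore the deleted edges. We do this for each removed tree edge, stopping as soon as the abort limit is passed.

The lists give the weights of the removed edges, and they contain all non-loop edges of $A/\Phi$. So there are at most $Q_i\le kq$ such edges, and an iteration takes expected time $O(kqm^\eps)$. The stored graphs are brought up to date when a head begins. Each change is due to a removal or to an edge output by the sampler, and each of these causes $O(1)$ changes per stratum. By Lemmas~\ref{lem:count} and~\ref{lem:prune}, the total expected time is $m^{1+2\eps}\log^{O(1)}m$. Replace $\eps$ by $\eps/3$.
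\end{proof}

The algorithm is strongly polynomial. The entries of the vectors $r$ are integer combinations of the costs with coefficients $m^{O(\log m)}$. Each finite scale is the magnitude of such an entry, divided at most $m^2$ times by $4m^2R$. For rational costs, all numbers therefore have polynomial length.

\section{Euclidean speedup}

We can now state our main theorem.

\begin{theorem}\label{thm:main}
Fix $\eps>0$, a dimension $d\ge2$, and a convex distance function on $\mathbb{R}^d$, such as the Euclidean one. Optimal radii for $n$ points can be found with $n\log^{O(1)}n$ expected real operations and in expected time $O(n^{1+\eps})$. In an arbitrary metric space, the bounds are $n^2\log^{O(1)}n$ and $O(n^{2+\eps})$.
\end{theorem}
\begin{proof}
In fixed dimension, $\NNG$ has $O(n)$ edges and can be built in expected time $O(n\log n)$; see~\cite{Epp}, which derives this from~\cite{Vaidya,Teng,EMT}. In any metric space it can be built in time $O(n^2)$. Apply Lemma~\ref{lem:reduce} and Theorem~\ref{thm:lp}.
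\end{proof}

The number of real operations is optimal up to the exponent of the logarithm.

\begin{theorem}\label{thm:lower}
Any algorithm that always finds optimal radii in the Euclidean plane uses $\Omega(n\log n)$ expected real operations on some input.
\end{theorem}
\begin{proof}
Given distinct reals $a_1,\dots,a_n$, take the $2n$ centers $(a_i,0)$ and $(a_i,1)$. Pairing them vertically shows that the optimum is at most $n$. If all gaps $|a_i-a_j|$ are at least one, radii $1/2$ attain this value. If some gap is smaller, pairing those four centers horizontally shows that the optimum is below $n$.

Append to the algorithm a test of whether the radii sum to $n$, and fix its random bits. The $n!$ permutations of $(1,\dots,n)$ lie in different connected components of the accepted inputs, since any path between two of them passes through a rejected input before two coordinates first meet. By Ben-Or's bound~\cite{BenOr}, the inputs accepted within $h$ real operations form $2^{O(h+n)}$ components. So at least half of the permutations need $\Omega(n\log n)$ operations. Now average over the random bits.
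\end{proof}

\section{Lower-bounding the radii}

Theorem~\ref{thm:lp} makes no use of the triangle inequality, so further constraints do not require a change of metric.

\begin{theorem}\label{thm:bounds}
Given reals $0\le a_i\le a_i'$ and integers $w_i$ of magnitude $n^{O(1)}$, one can maximize $\sum w_ir_i$ over nonoverlapping radii with $a_i\le r_i\le a_i'$, or report that there are none, within the bounds of Theorem~\ref{thm:main}.
\end{theorem}
\begin{proof}
The problem is feasible exactly when the radii $a_i$ are nonoverlapping. This holds exactly when $a_i\le\delta_i$ for all $i$ and $a_i+a_j\le d_{ij}$ on all edges of $\NNG$. In that case replace the interval $[0,\delta_i]$ in~\eqref{eq:box} by $[a_i,\min(a_i',\delta_i)]$, and use the objective $\sum w_i(y_{i^+}-y_{i^-})$. The proof of Lemma~\ref{lem:reduce} applies unchanged.
\end{proof}

Two questions remain open: whether $O(n\log n)$ real operations suffice, and whether the total time can be reduced to $n\log^{O(1)}n$.

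\end{document}
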